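# Complete classification of finite-volume conformal metrics of constant positive Q-curvature on $\mathbb R^3$ and $\mathbb R^4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all solutions of $(-\Delta)^{n/2}u=(n-1)!\,e^{nu}$ in $\mathbb R^n$ with finite volume $V=\int e^{nu}$, for $n=3,4$. Up to translation, a non-spherical solution is known to behave like $-x\cdot Hx$ at infinity, where $H\ne0$ is positive semidefinite. We prove that a pair $(H,V)$ occurs if and only if $\frac1n\dim\ker H<V/|S^n|<1$, and that it determines the solution up to translation. No symmetry, minimality or stability is assumed. In dimensions $n\ge5$ the same classification holds for all solutions of at most quadratic growth.

## 1. Introduction

Let $n\ge3$. A metric $e^{2u}|dx|^2$ on $\mathbb R^n$ has constant $Q$-curvature $(n-1)!$ and finite volume when
$$
(-\Delta)^{n/2}u=(n-1)!\,e^{nu}\quad\text{in }\mathbb R^n,\qquad V:=\int_{\mathbb R^n}e^{nu}\,dx<\infty. \tag{1}
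$$
For odd $n$ the equation is understood in distributions, with $(1+|x|)^{-2n}u\in L^1$, as in [H2]. The *spherical* solutions are $\log\frac{2\lambda}{1+\lambda^2|x-z|^2}$, with $\lambda>0$ and $z\in\mathbb R^n$. In dimension two there are no others (Chen–Li [CL]). In higher dimensions there are many others, as Chang and Chen [CC] discovered.

### 1.1. Previous results

The following structure theorem is due to Lin [L] for $n=4$, Martinazzi [M] for even $n$, Jin–Maalaoui–Martinazzi–Xiong [JMMX] for $n=3$, and Hyder [H2] for odd $n$. See also Wei–Xu [WX].

**Theorem A.** *Every solution of (1) is smooth and has the form*
$$
u=v-P,\qquad v(x)=\frac2{|S^n|}\int_{\mathbb R^n}\log\frac{1+|y|}{|x-y|}\,e^{nu(y)}\,dy, \tag{2}
$$
*where $P$ is a polynomial of degree at most $n-1$ that is bounded below. Moreover $v=-\alpha\log|x|+o(\log|x|)$ at infinity, with $\alpha=2V/|S^n|$. The polynomial $P$ is constant if and only if $u$ is spherical.*

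Conversely, any $u$ of the form (2) with $e^{nu}\in L^1$ and $\deg P\le n-1$ solves (1), because the kernel is a multiple of the fundamental solution.

For $n=3,4$ it follows that $P(x)=(x-z)\cdot H(x-z)+c$ with $H\ge0$. In these dimensions $V<|S^n|$ whenever $H\neq0$ [L, JMMX].

The existence theorem is due to Wei–Ye [WY] for $n=4$, Hyder–Martinazzi [HM] for even $n$, and Hyder [H1] for odd $n$. We state its quadratic case.

**Theorem B.** *For every positive definite $H$ and every $V\in(0,|S^n|)$, problem (1) has a solution of volume $V$ with $u=-x\cdot Hx-\alpha\log|x|+C+o(1)$.*

Two problems separate these theorems from a classification.

1. *Which pairs $(P,V)$ occur?* The constructions in [WY, HM, H1] need $P\to\infty$. Hyder and Martinazzi [HM, §1] ask whether, for $V<|S^n|$, the necessary condition $\int_{|x|>1}e^{-n(P+\alpha\log|x|)}dx<\infty$ is sufficient.
2. *How many solutions have given $P$ and $V$?* To my knowledge this was open even for positive definite $H$. The closest uniqueness theorems that I know concern functions of one variable. They are due to Ahrend–Lenzmann [AL], for Gaussian and other weights on $\mathbb R$, and to Li–Li–Wei–Yang [LLWY], for radial solutions with a power weight and constant $P$.

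### 1.2. New results

**Theorem 1.** *Let $n\ge3$ and $V>0$. Let $H\ne0$ be a symmetric positive semidefinite matrix, and put $d=\dim\ker H$. Consider solutions of (1) with volume $V$ and*
$$
u(x)=-x\cdot Hx+O(\log|x|)\qquad\text{as }|x|\to\infty. \tag{3}
$$

*(a) Such a solution exists if and only if*
$$
\frac dn\,|S^n|<V<|S^n|. \tag{4}
$$

*(b) Any two such solutions differ by a translation along $\ker H$. Under (4), exactly one of them satisfies $\int x\,e^{nu}dx=0$. We call it $u_{H,V}$.*

*(c) The function $u_{H,V}$ is invariant under all orthogonal maps commuting with $H$. The density $V^{-1}e^{nu_{H,V}}$ is a mixture of centered Gaussians whose covariances are diagonal in an eigenbasis of $H$.*

**Theorem 2 (complete classification).** *For $n=3$ and $n=4$, the solutions of (1) are exactly the spherical solutions and the functions*
$$
u_{H,V}(\,\cdot-z),\qquad 0\ne H\ge0,\qquad \frac{\dim\ker H}{n}<\frac V{|S^n|}<1,\qquad z\in\mathbb R^n .
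$$
*Different triples $(H,V,z)$ give different solutions. For $n\ge5$ this is the complete list of solutions with $u=O(|x|^2)$ at infinity.*

What is new is the uniqueness, part (c), and both the necessity and the sufficiency of the lower bound in (4) when $d\ge1$. We make no claim about polynomials of degree at least four, which occur only for $n\ge5$.

For $P=x\cdot Hx$, the integrability condition of [HM] reads $V>\frac d{2n}|S^n|$. So their question has a negative answer, and the true threshold is twice as large. For example, $P=x_1^2$ occurs in $\mathbb R^4$ exactly for $\frac34<V/|S^4|<1$, whereas integrability requires only $V/|S^4|>\frac38$.

### 1.3. Method

We start from the idea that Hyder and Wei [HW] used for $\Delta^2u+u^{-q}=0$ in $\mathbb R^3$. They write the solution as a potential plus a prescribed polynomial. They make a degenerate polynomial coercive by a small perturbation, and they remove the perturbation using a Pohozaev identity for the integral equation. With one such identity for each coordinate, this scheme gives the sharp range (4).

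For uniqueness we use the same perturbation and add a new argument. We sample $N$ points from $e^{nu}$ and attach a random conductance to each pair of points. Given the conductances, the points are almost Gaussian. In logarithmic coordinates, the law of the conductances is almost a critical point of a displacement convex functional. This functional depends only on $H$, $V$ and $N$. Hence two solutions produce almost the same random graph, and the graph determines the solution.

Particle approximations of (1) go back to Kiessling [K], and displacement convexity to McCann [Mc]. Gaussian mixtures combined with log-convexity of a determinant appear, for other purposes, in Brydges–Spencer [BS] and Eskenazis–Nayar–Tkocz [ENT]. Section 4.3 uses Gaussian integration by parts as in Stein's method.

## 2. Profiles and Pohozaev identities

Put $\Phi(x)=x/|x|^2$. For $\beta>0$ and $A=\operatorname{diag}(a_1,\dots,a_n)$ with $a_1\ge\dots\ge a_n\ge0$, consider
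$$
\nabla\log\rho=-Ax-\beta\,\Phi*\rho . \tag{5}
$$
A *solution* of (5) will always be a positive $C^1$ function in $L^1\cap L^\infty$. A *profile* is a solution of mass one. It is *centered* if $\int x\rho=0$. We often use the elementary bound
$$
\big\||x|^{-\theta}*f\big\|_\infty\le C(\|f\|_1+\|f\|_\infty),\qquad 0<\theta<2. \tag{6}
$$

Rotate so that $H$ is diagonal, and set
$$
A=2nH,\qquad \beta=\frac{2nV}{|S^n|},\qquad \rho=\frac{e^{nu}}V. \tag{7}
$$
By Theorem A, a solution of (1) satisfying (3) gives a profile. Conversely, a profile satisfies
$$
\rho=c\,e^{-x\cdot Ax/2-\beta U},\qquad U(x)=\int\log\frac{|x-y|}{1+|y|}\,\rho(y)\,dy, \tag{8}
$$
since $\nabla U=\Phi*\rho$. Thus $u=\frac1n\log(V\rho)$ has the form (2) with $P=x\cdot Hx+\text{const}$, so it satisfies (1) and (3). It therefore suffices to classify profiles. Condition (4) becomes $2d<\beta<2n$.

Write $x=(x',x'')$ with $x''\in\ker A=\mathbb R^d$, and put $\Theta(x)=|x''|^2/|x|^2$. In any Euclidean space, $\zeta_R=\zeta(\cdot/R)$ denotes a smooth, compactly supported, radially nonincreasing cutoff equal to $1$ on $B_R$.

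**Lemma 3.** *Let $\rho$ be a solution of (5) of mass $m$, where $A=0$ is allowed. For each $k$,*
$$
m=a_k\int x_k^2\rho\,dx+\frac\beta2\iint\frac{(x_k-y_k)^2}{|x-y|^2}\rho(x)\rho(y)\,dx\,dy, \tag{9}
$$
*the first term on the right being absent if $a_k=0$. If $a_k>0$, then $\int x_k\rho=0$.*

*Proof.* Multiply (5) by $\rho X$, where $X$ is a $C^1_c$ vector field. Integration by parts and symmetrization give
$$
\int\rho\operatorname{div}X=\int\rho\,Ax\cdot X+\frac\beta2\iint\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}\rho(x)\rho(y).
$$
The fields $X=\zeta_R\,x_k\mathbf e_k$ are uniformly Lipschitz. Letting $R\to\infty$ gives (9), by dominated and monotone convergence. The fields $X=\zeta_R\mathbf e_k$ have Lipschitz constant $O(1/R)$ and give the last assertion. ∎

**Lemma 4.** *If $A\ne0$ and $\rho$ is a profile, then $2d<\beta<2n$. Moreover $(1+|x|)^r\rho\in L^1\cap L^\infty$ for some $r\in(1,2)$.*

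*Proof.* Summing (9) over all $k$ gives $n=\int(x\cdot Ax)\rho+\beta/2>\beta/2$. Summing over the $k$ with $a_k=0$ gives
$$
d=\frac\beta2\iint\Theta(x-y)\rho(x)\rho(y)<\frac\beta2 .
$$

For all $x,y$ we have
$$
\frac{|x-y|}{1+|y|}\ge\frac{\min(1,|x-y|)}{2+|x|}.
$$
Use this in (8) for $|y|>R$. Since $\rho$ is bounded, we obtain
$$
\liminf_{|x|\to\infty}\frac{U(x)}{\log|x|}\ge\int_{B_R}\rho-\int_{B_R^c}\rho .
$$
Letting $R\to\infty$ shows that $\rho\le C_{\beta'}(1+|x|)^{-\beta'}e^{-x\cdot Ax/2}$ for every $\beta'<\beta$. The last claim follows at once if $d=0$. If $d\ge1$, it follows from $\beta>2d\ge d+1$. ∎

Thus, for $A\neq0$, every profile has a barycenter, and the barycenter lies in $\ker A$. Translations along $\ker A$ preserve (5), so every profile is such a translate of a centered one.

## 3. Two finite-dimensional lemmas

Let $E$ be the set of pairs $e=\{i,j\}\subset\{1,\dots,N\}$ with $i\ne j$. For $s,\sigma\in\mathbb R^E$, define symmetric $N\times N$ matrices $L=L(s)$ and $L_\sigma=L_\sigma(s)$ by
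$$
f\cdot Lf=\sum_{e=\{i,j\}}e^{s_e}(f_i-f_j)^2,\qquad f\cdot L_\sigma f=\sum_{e=\{i,j\}}\sigma_ee^{s_e}(f_i-f_j)^2 .
$$
For $b>0$ put $w_b(s)=\log\det(L(s)+b)$. We write $\|\cdot\|_{\rm HS}$ for the Hilbert–Schmidt norm.

**Lemma 5.** *For all $s,\tilde s\in\mathbb R^E$,*
$$
(\nabla w_b(\tilde s)-\nabla w_b(s))\cdot(\tilde s-s)\ge b^2\big\|(L(\tilde s)+b)^{-1}-(L(s)+b)^{-1}\big\|_{\rm HS}^2 .
$$

*Proof.* Put $\sigma=\tilde s-s$ and $\Sigma=\operatorname{diag}(\sigma)$. Primes denote derivatives along the segment $s+\tau\sigma$, $0\le\tau\le1$.

At a point of the segment, let $B$ be the weighted incidence matrix, so that
$$
L=B^TB,\qquad L'=B^T\Sigma B,\qquad L''=B^T\Sigma^2B .
$$
With $K=(L+b)^{-1}$ and $Y=BKB^T$,
$$
w_b''=\operatorname{tr}(KL'')-\operatorname{tr}(KL'KL')=\operatorname{tr}\big(\Sigma Y\Sigma(I-Y)\big).
$$
Let $Z=BB^T$. Then $Y=Z(Z+b)^{-1}$ and $I-Y=b(Z+b)^{-1}$. Both matrices dominate $bZ(Z+b)^{-2}=bBK^2B^T\ge0$. Hence
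$$
w_b''\ge b^2\operatorname{tr}(K^2L'K^2L')=b^2\|KL'K\|_{\rm HS}^2=b^2\|K'\|_{\rm HS}^2 .
$$
Integrate in $\tau$ and apply the Cauchy–Schwarz inequality. ∎

The next lemma is a form of the displacement convexity of entropy. We need it for a non-quadratic cost, so we give a proof.

**Lemma 6.** *Let $p\ge4$ be an even integer, and let $c(\sigma)=\sum_{e=1}^M(\sigma_e^2+\sigma_e^p)$ on $\mathbb R^M$. Let $Q,\tilde Q$ be positive $C^1$ probability densities on $\mathbb R^M$ with finite $p$-th moments. Assume that $\int|\nabla\log Q|^2Q$ and $\int|\nabla\log\tilde Q|^2\tilde Q$ are finite. Then for every coupling $\pi^*$ of $Q$ and $\tilde Q$ there is a coupling $\pi$ such that, with $\sigma=\tilde s-s$, we have $\int c(\sigma)\,d\pi\le\int c(\sigma)\,d\pi^*$ and*
$$
\int\big(\nabla\log\tilde Q(\tilde s)-\nabla\log Q(s)\big)\cdot\sigma\;d\pi(s,\tilde s)\ge0. \tag{10}
$$

*Proof. Step 1: compact supports.* Suppose instead that $Q,\tilde Q$ are probability densities in $C^1_c$. We show that a coupling $\pi$ minimizing $\int c(\sigma)\,d\pi$ satisfies (10).

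By Kantorovich duality [V, Theorem 5.10], there is a continuous $\varphi$ such that $\pi$ is concentrated on the pairs $(s,\tilde s)$ for which $\tilde s$ attains
$$
\psi(s)=\min_{t\in\operatorname{supp}\tilde Q}\big(c(t-s)-\varphi(t)\big).
$$
The function $\psi$ is locally semiconcave, hence twice differentiable almost everywhere. At such a point $s$,
$$
\nabla\psi(s)=-\nabla c(\sigma),\qquad D^2\psi(s)\le D^2c(\sigma).
$$
Since $D^2c\ge2I$, the map $\nabla c$ is a diffeomorphism. Therefore $\tilde s=T(s):=s+(\nabla c)^{-1}(-\nabla\psi(s))$. The approximate differential
$$
DT=D^2c(\sigma)^{-1}\big(D^2c(\sigma)-D^2\psi(s)\big)
$$
has nonnegative real eigenvalues.

By symmetry, $s$ is also a function of $\tilde s$. So $T$ is injective on a subset $\Omega\subset\{Q>0\}$ of full measure, on which we may assume all the preceding statements hold. The change of variables formula [AGS, Lemma 5.5.3] gives, almost everywhere on $\Omega$,
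$$
J:=\det DT(s)=Q(s)/\tilde Q(\tilde s).
$$

For $0<\tau<1$, the map $T_\tau(s)=s+\tau(T(s)-s)$ is injective on $\Omega$. Indeed, suppose $s_1+\tau\sigma_1=s_2+\tau\sigma_2$. The definition of $\psi$ gives
$$
\begin{aligned}
c(\sigma_1)+c(\sigma_2)&\le c(T(s_2)-s_1)+c(T(s_1)-s_2)\\
&=c(\tau\sigma_1+(1-\tau)\sigma_2)+c((1-\tau)\sigma_1+\tau\sigma_2).
\end{aligned}
$$
Strict convexity forces $\sigma_1=\sigma_2$, and then $s_1=s_2$.

Because the eigenvalues of $DT$ are nonnegative,
$$
\det DT_\tau\ge(1-\tau+\tau J^{1/M})^M\ge1+\tau M(J^{1/M}-1).
$$
The area formula now yields
$$
\int_\Omega Q(s+\tau\sigma)\big(1+\tau M(J^{1/M}-1)\big)\,ds\le1=\int_\Omega Q(s)\,ds .
$$
Subtract the right side, divide by $\tau$, and let $\tau\downarrow0$. Both $\Omega$ and $\sigma$ are bounded, so dominated convergence and Fatou's lemma give
$$
\int\nabla\log Q(s)\cdot\sigma\,d\pi\le M\int(1-J^{1/M})\,d\pi .
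$$
Exchanging $Q$ and $\tilde Q$ gives
$$
-\int\nabla\log\tilde Q(\tilde s)\cdot\sigma\,d\pi\le M\int(1-J^{-1/M})\,d\pi .
$$
Adding these and using $J^{1/M}+J^{-1/M}\ge2$ proves (10).

*Step 2: approximation.* Let $Q_R=\zeta_R^2Q/\int\zeta_R^2Q$, define $\tilde Q_R$ in the same way, and let $\pi_R$ be an optimal coupling of the two.

The measure $\zeta_R(s)^2\zeta_R(\tilde s)^2\pi^*$ has marginals at most $Q_R$ and $\tilde Q_R$. The two remainders have the same mass, and the integral of $1+|s|^p$ against each tends to $0$. Completing the measure by the normalized product of the remainders shows that
$$
\limsup_{R\to\infty}\int c\,d\pi_R\le\int c\,d\pi^* .
$$
A subsequence of $\pi_R$ converges weakly to a coupling $\pi$ of $Q$ and $\tilde Q$. It satisfies the cost bound by lower semicontinuity.

The difference $\nabla\log Q_R-\nabla\log Q=2\nabla\zeta_R/\zeta_R$ is $O(1/R)$ in $L^2(Q_R)$, and likewise for $\tilde Q$. By Step 1, the integrand in (10) therefore has $\pi_R$-integral at least $-o(1)$. This integrand is continuous. By Hölder's inequality it is bounded in $L^{4/3}(\pi_R)$, uniformly for large $R$. We may thus pass to the limit. ∎

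## 4. Uniqueness

**Theorem 7.** *If $A\neq0$, then (5) has at most one centered profile. It is a mixture of centered Gaussians with diagonal covariances, and it attains its maximum at the origin.*

Throughout this section $a_1>0$, the function $\rho$ is a centered profile, and $r\in(1,2)$ is given by Lemma 4. Constants $C$ do not depend on $N$.

### 4.1. The random graph of a profile

For $N\ge2$ put
$$
\eta=N^{-1/4},\qquad\kappa=\frac\beta{2N},\qquad b_k=a_k+\eta,\qquad \mu=\frac{\rho\,e^{-\eta|x|^2/2}}{\int\rho\,e^{-\eta|x|^2/2}} .
$$
Since $1-e^{-\eta|x|^2/2}\le(\eta|x|^2)^{r/2}$, Lemma 4 gives
$$
\mu\le C\rho,\qquad\|\mu-\rho\|_1+\|\mu-\rho\|_\infty\le C\eta^{r/2}. \tag{11}
$$

Let $x_1,\dots,x_N\in\mathbb R^n$ have law $\mu$. Let $\omega_e$, $e\in E$, have the Gamma density $\omega^{\kappa-1}e^{-\omega}/\Gamma(\kappa)$. Take all these variables independent. For $e=\{i,j\}$ define
$$
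D_e=|x_i-x_j|^2+\eta^2,\qquad s_e=\log\frac{2\omega_e}{D_e},
$$
and put $L=L(s)$. Write $x^k\in\mathbb R^N$ for the vector of $k$-th coordinates of the $N$ points.

The joint density of $(x,s)$ is $\prod_i\mu(x_i)\prod_e\omega_e^\kappa e^{-\omega_e}/\Gamma(\kappa)$, where $\omega_e=e^{s_e}D_e/2$. Up to a constant factor it equals
$$
\exp\Big(F(x)+\sum_e\big(\kappa s_e-\tfrac12\eta^2e^{s_e}\big)-\frac12\sum_{k=1}^nx^k\cdot(L+b_k)x^k\Big), \tag{12}
$$
where
$$
F(x)=\sum_i\big(\log\rho(x_i)+\tfrac12x_i\cdot Ax_i\big)+\kappa\sum_e\log D_e .
$$

The profile enters (12) only through $F$, and equation (5) makes $g:=\nabla F$ small. Indeed, with $\Phi_\eta(x)=x/(|x|^2+\eta^2)$,
$$
\nabla_{x_i}F=\frac\beta N\sum_{j\ne i}\Phi_\eta(x_i-x_j)-\beta\,(\Phi*\rho)(x_i).
$$
We have $|\Phi_\eta|\le\min(|x|^{-1},\eta^{-1})$ and $|\Phi-\Phi_\eta|\le\eta^{r/2}|x|^{-1-r/2}$. By (6) and (11),
$$
\|\Phi_\eta*\mu-\Phi*\rho\|_\infty\le C\eta^{r/2}.
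$$
So, given $x_i$, the vector $\nabla_{x_i}F$ has mean $O(\eta^{r/2})$ and variance at most $\beta^2/(N\eta^2)=\beta^2\eta^2$. Hence
$$
\mathbb E|g|^2\le CN\eta^r. \tag{13}
$$

For fixed $N$ the function $g$ is bounded, so (12) has Gaussian decay in $x$. Put $g^k=\nabla_{x^k}F$. Integration by parts in $x^k$ gives
$$
\mathbb E\big[(L+b_k)x^k\cdot X\,\big|\,s\big]=\mathbb E\big[\operatorname{div}_{x^k}X+g^k\cdot X\,\big|\,s\big] \tag{14}
$$
for every smooth $X:\mathbb R^{nN}\to\mathbb C^N$ such that $X$ and $DX$ grow at most polynomially. The field $X$ may depend on $s$.

Let $Q$ be the density of $s$. It is positive and $C^1$, and $\partial_{s_e}\log Q=\mathbb E[\kappa-\omega_e\mid s]$. Hence $\int|\nabla\log Q|^2Q<\infty$. Next, $|\log D_e|\le2\big|\log|x_i-x_j|\big|+\log2$, so (11) and Lemma 4 give
$$
\mathbb E|\log D_e|^p\le C_p\qquad\text{for every }p\geq1. \tag{15}
$$
Since $\log\omega_e$ also has all moments, $Q$ satisfies the hypotheses of Lemma 6.

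Define
$$
W(s)=\sum_e\big(\tfrac12\eta^2e^{s_e}-\kappa s_e\big)+\frac12\sum_{k=1}^nw_{b_k}(s).
$$
Every summand is convex, and $W$ depends only on $A$, $\beta$ and $N$.

Fix $\sigma\in\mathbb R^E$. Differentiating (12) in $s$ gives
$$
\sigma\cdot\nabla\log Q(s)=\sum_e\sigma_e\big(\kappa-\tfrac12\eta^2e^{s_e}\big)-\frac12\sum_k\mathbb E[x^k\cdot L_\sigma x^k\mid s].
$$
Put $K_k=(L+b_k)^{-1}$ and apply (14) to $X=K_kL_\sigma x^k$. Its divergence is $\operatorname{tr}(K_kL_\sigma)=\sigma\cdot\nabla w_{b_k}$. We obtain
$$
\sigma\cdot\nabla\log Q(s)=-\sigma\cdot\nabla W(s)-\mathbb E[\mathcal R(\sigma)\mid s],\qquad \mathcal R(\sigma):=\frac12\sum_kg^k\cdot K_kL_\sigma x^k. \tag{16}
$$
To estimate the remainder, we use
$$
|f\cdot L_\sigma h|\le\|\sigma\|_\infty(f\cdot Lf)^{1/2}(h\cdot Lh)^{1/2},\qquad K_kLK_k\le\eta^{-1},\qquad \sum_kx^k\cdot Lx^k\le2\sum_e\omega_e .
$$
These give
$$
|\mathcal R(\sigma)|\le\eta^{-1/2}\,|g|\,\|\sigma\|_\infty\Big(\sum_e\omega_e\Big)^{1/2}. \tag{17}
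$$

### 4.2. Two profiles have almost the same graph

Let $\tilde\rho$ be a second centered profile for the same $A$ and $\beta$. Mark its objects with tildes, and choose one $r$ that works for both profiles. For $\lambda>0$ put
$$
G_k=(L+b_k+\lambda)^{-1}.
$$

**Proposition 8.** *There are couplings of $Q$ and $\tilde Q$ such that, for every fixed $\lambda>0$ and every $k$,*
$$
\mathbb E\|G_k-\tilde G_k\|_{\rm HS}^2=o(N)\qquad\text{as }N\to\infty.
$$

*Proof.* Fix an even integer $p>16/(r-1)$. First couple the two models by using the same variables $\omega_e$ and independent points. Then $\tilde s_e-s_e=\log D_e-\log\tilde D_e$. By (15), this coupling has cost at most $CN^2$.

Lemma 6 gives a new coupling $(s,\tilde s)$ that satisfies (10), and for which $\sigma=\tilde s-s$ obeys
$$
\mathbb E\|\sigma\|_\infty^p\le CN^2. \tag{18}
$$
Given $(s,\tilde s)$, sample $x$ from its conditional law given $s$, and sample $\tilde x$ from its conditional law given $\tilde s$. Each of $(x,s)$ and $(\tilde x,\tilde s)$ then has its original law. Formula (16) remains valid for the random vector $\sigma$ if we condition on $(s,\tilde s)$.

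By (10) and (16),
$$
\mathbb E\big[(\nabla W(\tilde s)-\nabla W(s))\cdot\sigma\big]\le\mathbb E|\mathcal R(\sigma)|+\mathbb E|\tilde{\mathcal R}(\sigma)|. \tag{19}
$$
The sum $\sum_e\omega_e$ is Gamma distributed with shape $\beta(N-1)/4$, so its second moment is at most $CN^2$. Apply Hölder's inequality with exponents $2,4,4$ to (17), and use (13) and (18). The right side of (19) is then at most
$$
C(N\eta^{r-1})^{1/2}N^{2/p}N^{1/2}=CN^{1-\frac{r-1}8+\frac2p}=o(N).
$$
By convexity of the summands of $W$ and by Lemma 5, the left side of (19) is at least
$$
\tfrac12a_1^2\,\mathbb E\big\|(L+b_1)^{-1}-(\tilde L+b_1)^{-1}\big\|_{\rm HS}^2 .
$$
Finally, the resolvent identity gives
$$
G_k-\tilde G_k=G_k(L+b_1)\big[(L+b_1)^{-1}-(\tilde L+b_1)^{-1}\big](\tilde L+b_1)\tilde G_k .
$$
The two outer factors have operator norm at most $\max(1,(a_1+1)/\lambda)$. ∎

### 4.3. The graph determines the profile

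Decompose
$$
x^k=h^k+y^k,\qquad h^k=\lambda G_kx^k,\qquad y^k=G_k(L+b_k)x^k .
$$
We show that $h^k$ is negligible and that $y^k$ is almost Gaussian given the graph. The first fact is where we use that $\rho$ is centered.

**Lemma 9.** *For each $k$, $\displaystyle\lim_{\lambda\to0}\limsup_{N\to\infty}\frac1N\mathbb E\|h^k\|_1=0$.*

*Proof. Step 1: an expansion property.* Fix $\gamma\in(0,\frac12)$. We claim that there is $c_\gamma>0$ such that, with probability tending to one,
$$
\sum_{i\in I,\,j\in J}e^{s_{\{i,j\}}}\ge c_\gamma N\quad\text{for all disjoint }I,J\text{ with }|I|,|J|\ge\gamma N. \tag{20}
$$
Let $I',J'$ be disjoint sets of size at least $\gamma N/2$. The sum $S$ of the $\omega_e$ over the edges between them is Gamma distributed with shape at least $\beta\gamma^2N/8$. For $\varepsilon=\varepsilon(\beta,\gamma)$ small enough,
$$
\mathbb P(S\le\varepsilon N)\le e^N\,\mathbb Ee^{-S/\varepsilon}\le e^N(1+1/\varepsilon)^{-\beta\gamma^2N/8}\le4^{-N}.
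$$
There are at most $3^N$ pairs $(I',J')$. So, with probability tending to one, all these sums exceed $\varepsilon N$.

By (11), choose $R_0$ with $\int_{B_{R_0}^c}\mu\le\gamma/4$ for all $N$. With probability tending to one, at most $\gamma N/2$ points lie outside $B_{R_0}$. Remove their indices from $I$ and $J$. On the remaining edges $e^{s_e}\ge2\omega_e/(4R_0^2+1)$, and (20) follows.

*Step 2: truncation.* The matrix $\lambda G_k$ is symmetric. It has nonnegative entries by the discrete maximum principle, and all its row sums equal $\lambda/(b_k+\lambda)\le1$. It therefore contracts $\ell^1$ and $\ell^\infty$, and it does not increase the absolute value of the mean $\bar z=\frac1N\sum_iz_i$ of a vector $z$.

Let $z$ be $x^k$ with each entry truncated to $[-R,R]$. Put $f=\lambda G_kz$ and $\delta_R=\int_{|x|>R}|x|\rho$. By (11), the law of large numbers and the centering of $\rho$,
$$
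\frac1N\mathbb E\|h^k-f\|_1\le C\delta_R,\qquad\limsup_{N\to\infty}\mathbb E|\bar f|\le\limsup_{N\to\infty}\mathbb E|\bar z|\le\delta_R .
$$
Moreover $\|f\|_\infty\le R$ and $f\cdot Lf\le\lambda|z|^2\le\lambda R^2N$.

Suppose that $\lambda R^2<c_\gamma\gamma^2$ and that (20) holds. Let $f_*$ be a median of the entries of $f$. Then fewer than $\gamma N$ entries satisfy $f_i\ge f_*+\gamma$. Otherwise (20), applied to these indices and to $\{j:f_j\le f_*\}$, would give $f\cdot Lf\ge c_\gamma\gamma^2N$. In the same way, fewer than $\gamma N$ entries satisfy $f_i\le f_*-\gamma$.

Hence $\frac1N\sum_i|f_i-f_*|\le\gamma(1+4R)$, and so $\frac1N\|f\|_1\le|\bar f|+2\gamma(1+4R)$. When (20) fails we use $\|f\|_\infty\le R$. Altogether,
$$
\limsup_{\lambda\to0}\limsup_{N\to\infty}\frac1N\mathbb E\|h^k\|_1\le C\delta_R+2\gamma(1+4R).
$$
Let $\gamma\to0$ and then $R\to\infty$. ∎

Put $\hat\rho(\xi)=\int e^{\mathrm i\xi\cdot x}\rho\,dx$, and define
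$$
t_{ik}=(G_k-\lambda G_k^2)_{ii}\ge0,\qquad\Psi_{N,\lambda}(\xi)=\mathbb E\,\frac1N\sum_{i=1}^N\exp\Big(-\frac12\sum_kt_{ik}\xi_k^2\Big).
$$

**Proposition 10.** *There are numbers $\varepsilon_{N,\lambda}$ with $\lim_{\lambda\to0}\limsup_{N\to\infty}\varepsilon_{N,\lambda}=0$ such that*
$$
|\hat\rho(\xi)-\Psi_{N,\lambda}(\xi)|\le(1+|\xi|)\,\varepsilon_{N,\lambda}\qquad\text{for all }\xi\in\mathbb R^n .
$$

*Proof.* Fix $i$. Put $y_i=(y_i^1,\dots,y_i^n)$ and $\phi(\tau)=\mathbb E[e^{\mathrm i\tau\xi\cdot y_i}\mid s]$. Apply (14) with $X$ equal to $e^{\mathrm i\tau\xi\cdot y_i}$ times the $i$-th column of $G_k$. This gives
$$
\mathbb E[y_i^ke^{\mathrm i\tau\xi\cdot y_i}\mid s]=\mathrm i\tau\xi_kt_{ik}\,\phi(\tau)+\mathbb E[(G_kg^k)_i\,e^{\mathrm i\tau\xi\cdot y_i}\mid s].
$$
Consequently
$$
\Big|\phi'(\tau)+\tau\Big(\sum_kt_{ik}\xi_k^2\Big)\phi(\tau)\Big|\le\mathbb E\Big[\,\Big|\sum_k\xi_k(G_kg^k)_i\Big|\ \Big|\ s\Big].
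$$
Since $\phi(0)=1$ and $t_{ik}\ge0$, integrating this differential inequality shows that its right side also bounds $|\phi(1)-\exp(-\frac12\sum_kt_{ik}\xi_k^2)|$.

Average over $i$ and $s$. Using $0\le G_k\le\lambda^{-1}$ and (13), we get
$$
\Big|\mathbb E\frac1N\sum_ie^{\mathrm i\xi\cdot y_i}-\Psi_{N,\lambda}(\xi)\Big|\le C|\xi|\lambda^{-1}\eta^{r/2}.
$$
Replacing $y_i$ by $x_i$ changes the first term by at most $|\xi|\sum_k\frac1N\mathbb E\|h^k\|_1$ and turns it into $\hat\mu(\xi)$. Lemma 9 and (11) finish the proof. ∎

### 4.4. Proof of Theorem 7

Let $\rho$ and $\tilde\rho$ be centered profiles. Since $0\le G_k,\tilde G_k\le\lambda^{-1}$,
$$
\sum_i|t_{ik}-\tilde t_{ik}|^2\le9\|G_k-\tilde G_k\|_{\rm HS}^2 .
$$
By Proposition 8, $\Psi_{N,\lambda}(\xi)-\tilde\Psi_{N,\lambda}(\xi)\to0$ as $N\to\infty$, for each fixed $\lambda$ and $\xi$. Letting $\lambda\to0$ in Proposition 10 shows that $\rho$ and $\tilde\rho$ have the same Fourier transform. Hence $\rho=\tilde\rho$.

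Each $\Psi_{N,\lambda}$ has the form $\int\exp(-\frac12\sum_kt_k\xi_k^2)\,d\nu(t)$, where $\nu$ is a probability measure on $[0,\infty)^n$. By Proposition 10, a sequence of these functions converges pointwise to $\hat\rho$, which is continuous at $0$. By the continuity theorem for Laplace transforms, $\hat\rho$ has the same form. So $\rho$ is a Gaussian mixture of the stated kind.

In particular $\hat\rho\ge0$. By Fourier inversion, the convolution of $\rho$ with any centered Gaussian is maximal at $0$. Letting the variance tend to zero gives $\rho\le\rho(0)$. ∎

## 5. Existence in the sharp range

**Theorem 11.** *If $A\ne0$ and $2d<\beta<2n$, then (5) has a profile.*

*Proof.* For $d=0$ this is Theorem B, so let $d\ge1$. Following [HW], replace $A$ by $A+\varepsilon I$. Theorem B gives a profile $\rho_\varepsilon$ for this matrix. It is centered by Lemma 3, so $M_\varepsilon:=\rho_\varepsilon(0)=\max\rho_\varepsilon$ by Theorem 7. The identities (9) give, uniformly in $\varepsilon$,
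$$
\iint|x'-y'|^2\rho_\varepsilon(x)\rho_\varepsilon(y)\le C,\qquad\frac\beta2\iint\Theta(x-y)\rho_\varepsilon(x)\rho_\varepsilon(y)\le d. \tag{21}
$$

*Step 1: a compactness fact.* Let $f_j$ be profiles for matrices $A_j\to A_\infty$ and a fixed $\beta$. Suppose that $f_j(0)=\max f_j$ converges to a positive finite number. By (5) and (6), $\nabla\log f_j$ is locally uniformly bounded. So a subsequence converges locally uniformly to a positive bounded function $f$ of mass $m\in(0,1]$. Since $|\Phi|\le1/R$ outside $B_R$, also $\Phi*f_j\to\Phi*f$ locally uniformly. Thus $f$ solves (5) with matrix $A_\infty$.

*Step 2: no concentration.* Suppose that $M_\varepsilon\to\infty$ along a sequence $\varepsilon\to0$. The functions $M_\varepsilon^{-1}\rho_\varepsilon(M_\varepsilon^{-1/n}x)$ are profiles for the matrices $M_\varepsilon^{-2/n}(A+\varepsilon I)\to0$. Step 1 gives a solution with matrix $0$ and mass $m\in(0,1]$. Summing (9) gives $nm=\beta m^2/2$. Hence $\beta\ge2n$, a contradiction.

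*Step 3: no vanishing.* Suppose that $M_\varepsilon\to0$ along a sequence. By (21), for every $R$,
$$
1-\frac{2d}\beta\le\iint\frac{|x'-y'|^2}{|x-y|^2}\rho_\varepsilon(x)\rho_\varepsilon(y)\le M_\varepsilon|B_R|+\frac C{R^2}.
$$
Letting $\varepsilon\to0$ and then $R\to\infty$ contradicts $\beta>2d$.

*Step 4: no loss of mass.* By Steps 1–3, along a sequence $\varepsilon\to0$ the $\rho_\varepsilon$ converge locally uniformly to a solution $\rho$ of (5) with matrix $A$ and mass $m\in(0,1]$. By (9),
$$
dm=\frac\beta2\iint\Theta(x-y)\rho(x)\rho(y)\le\frac\beta2m^2,\qquad\text{so}\qquad\beta m\ge2d. \tag{22}
$$
If $|x|<R$ and $|y|>R'>R$, then $1-\Theta(x-y)\le|x'-y'|^2/(R'-R)^2$. Together with (21), this gives
$$
\frac{2d}\beta\ge\iint_{B_R\times B_R}\Theta(x-y)\rho_\varepsilon(x)\rho_\varepsilon(y)+2\Big(\int_{B_R}\rho_\varepsilon\Big)\Big(1-\int_{B_{R'}}\rho_\varepsilon\Big)-\frac{2C}{(R'-R)^2}.
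$$
Let $\varepsilon\to0$, then $R'\to\infty$, then $R\to\infty$. Using (22), we get $d\ge dm+\beta m(1-m)$, and therefore
$$
d(1-m)\ge2d(1-m).
$$
Hence $m=1$, and $\rho$ is a profile. ∎

## 6. Proofs of the main theorems

*Proof of Theorem 1.* Use the correspondence (7). Part (a) follows from Lemma 4 and Theorem 11. Part (b) follows from Theorem 7 and the remark after Lemma 4.

If $O$ is orthogonal and commutes with $H$, then $u_{H,V}(Ox)$ is a centered solution with the same $H$ and $V$. By (b) it equals $u_{H,V}$. The mixture property is part of Theorem 7. This proves (c). ∎

*Proof of Theorem 2.* Let $u$ be a non-spherical solution. If $n\in\{3,4\}$, or if $u=O(|x|^2)$, then the polynomial $P$ of Theorem A has degree two. It is bounded below, so $P(x)=(x-z_0)\cdot H(x-z_0)+c$ with $0\ne H\ge0$.

Thus $u(\cdot+z_0)$ satisfies (3). By Theorem 1, condition (4) holds and $u=u_{H,V}(\cdot-z)$ for some $z$. Conversely, every function in the list solves (1).

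The parameters are determined by $u$: the number $V$ is the volume, $x\cdot Hx=-\lim_{t\to\infty}u(tx)/t^2$, and $z=V^{-1}\int x\,e^{nu}dx$. ∎

**Corollary 12.** *For $n=3,4$ and each $V\in(0,|S^n|]$, problem (1) has exactly one radial solution of volume $V$, up to the dilations $u\mapsto u(\lambda\,\cdot)+\log\lambda$.*

*Proof.* For $V=|S^n|$ the solution is spherical. For $V<|S^n|$, a radial solution has $z=0$ and $H=hI$ with $h>0$. Each $u_{hI,V}$ is radial by Theorem 1(c). By uniqueness, $u_{H,V}(\lambda x)+\log\lambda=u_{\lambda^2H,V}(x)$. ∎

## References

[AL] M. Ahrend, E. Lenzmann, *Uniqueness for the nonlocal Liouville equation in $\mathbb R$*, arXiv:2203.15843.

[AGS] L. Ambrosio, N. Gigli, G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed., Birkhäuser, 2008.

[BS] D. Brydges, T. Spencer, *Fluctuation estimates for sub-quadratic gradient field actions*, J. Math. Phys. 53 (2012).

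[CC] S.-Y. A. Chang, W. Chen, *A note on a class of higher order conformally covariant equations*, Discrete Contin. Dyn. Syst. 7 (2001), 275–281.

[CL] W. Chen, C. Li, *Classification of solutions of some nonlinear elliptic equations*, Duke Math. J. 63 (1991), 615–622.

[ENT] A. Eskenazis, P. Nayar, T. Tkocz, *Gaussian mixtures: entropy and geometric inequalities*, Ann. Probab. 46 (2018).

[H1] A. Hyder, *Existence of entire solutions to a fractional Liouville equation in $\mathbb R^n$*, arXiv:1502.02685.

[H2] A. Hyder, *Structure of conformal metrics on $\mathbb R^n$ with constant Q-curvature*, arXiv:1504.07095.

[HM] A. Hyder, L. Martinazzi, *Conformal metrics on $\mathbb R^{2m}$ with constant Q-curvature, prescribed volume and asymptotic behavior*, Discrete Contin. Dyn. Syst. 35 (2015), 283–299.

[HW] A. Hyder, J. Wei, *Non-radial solutions to a bi-harmonic equation with negative exponent*, arXiv:1905.11491.

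[JMMX] T. Jin, A. Maalaoui, L. Martinazzi, J. Xiong, *Existence and asymptotics for solutions of a non-local Q-curvature equation in dimension three*, arXiv:1309.4299.

[K] M. K.-H. Kiessling, *Statistical mechanics approach to some problems in conformal geometry*, Physica A 279 (2000).

[LLWY] H. Li, T. Li, J. Wei, W. Yang, *Uniqueness and symmetry breaking for singular Q-curvature equations in $\mathbb R^n$*, arXiv:2610.11056.

[L] C.-S. Lin, *A classification of solutions of a conformally invariant fourth order equation in $\mathbb R^n$*, Comment. Math. Helv. 73 (1998), 206–231.

[M] L. Martinazzi, *Classification of solutions to the higher order Liouville's equation on $\mathbb R^{2m}$*, Math. Z. 263 (2009), 307–329.

[Mc] R. J. McCann, *A convexity principle for interacting gases*, Adv. Math. 128 (1997), 153–179.

[V] C. Villani, *Optimal Transport: Old and New*, Springer, 2009.

[WX] J. Wei, X. Xu, *Classification of solutions of higher order conformally invariant equations*, Math. Ann. 313 (1999), 207–228.

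[WY] J. Wei, D. Ye, *Nonradial solutions for a conformally invariant fourth order equation in $\mathbb R^4$*, Calc. Var. Partial Differential Equations 32 (2008), 373–386.
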